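\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Fbar}{\overline{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GU}{\mathrm{GU}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PSU}{\mathrm{PSU}}
\newcommand{\PSp}{\mathrm{PSp}}
\newcommand{\PGSp}{\mathrm{PGSp}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\rk}{\mathrm{rk}\,}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
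\newtheorem{prop}[theorem]{Proposition}

\begin{document}

\title[The inverse Galois problem with fixed ramification]
{Hypergeometric sheaves and the inverse Galois problem with fixed ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every prime power $q$ there is a finite set $S$ of primes such that, for all sufficiently large $n$, the groups $\SL_n(\F_q)$, $\SU_n(\F_q)$ and, if $q$ is odd and $n$ is even, $\Sp_n(\F_q)$ are Galois groups of extensions of $\Q$ unramified outside $S$. The set $S$ does not depend on $n$.
\end{abstract}

\maketitle

\section{Introduction}

A refined form of the inverse Galois problem asks for the finite quotients of $G_{\Q,S}$, the Galois group of the largest extension of $\Q$ unramified outside a finite set of primes $S$ and $\infty$. Each finite group is a quotient in at most finitely many ways, by the theorem of Hermite and Minkowski. It is therefore not clear that a single $S$ should accommodate a whole series of simple groups.

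Extending work of Wiese \cite{Wi}, Khare, Larsen and Savin \cite{KLS} used automorphic forms to realize symplectic groups with very few ramified primes.

\begin{theorem}[\cite{KLS}]\label{kls}
Let $\ell$ be a prime and $n$ an even integer. For infinitely many $k$, one of $\PSp_n(\F_{\ell^k})$ and $\PGSp_n(\F_{\ell^k})$ is a quotient of $G_{\Q,\{\ell,v\}}$ for some prime $v$ depending on $n$ and $k$.
\end{theorem}

Here the finite field cannot be prescribed. Geometric methods do prescribe it when the rank is large: see V\"olklein \cite{Vo}, Dettweiler and Reiter \cite{DR1}, and Nesterov \cite{Ne}. For instance, $\SL_n(\F_q)$ is the group of a regular extension of $\Q(t)$ if $q>3$ is odd and $n>8\varphi(q-1)+11$ \cite[Corollary 3.2.3]{DR2}. One then descends to $\Q$ by Hilbert's irreducibility theorem. The value of $t$, and with it the set of ramified primes, changes with $n$. Sieve methods can bound the number of these primes \cite{BS}, but do not confine them to a fixed set. For alternating and symmetric groups, Roberts and Venkatesh \cite{RV} conjectured that a suitable fixed set admits infinitely many degrees.

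We prescribe the field, fix the ramified primes, and obtain every large rank.

\begin{theorem}\label{main}
Let $q$ be a prime power. There are a finite set of primes $S$ and an integer $n_0$ such that, for every $n\ge n_0$, the following groups are quotients of $G_{\Q,S}$:
$$\SL_n(\F_q),\qquad \SU_n(\F_q),\qquad \Sp_n(\F_q)\quad(q\text{ odd},\ n\text{ even}).$$
\end{theorem}

Thus one group $G_{\Q,S}$ maps onto all but finitely many of the simple groups $\PSL_n(\F_q)$, $\PSU_n(\F_q)$ and, for odd $q$, $\PSp_n(\F_q)$.

The representations are fibers of the convolution of two sheaves on the line. The first is fixed. It has metacyclic monodromy and determines the field and the type of the group. The second is hypergeometric, of large rank, and its local eigenvalues are roots of unity whose orders involve only finitely many primes. Such a convolution has good reduction outside a fixed set. We specialize it at one of finitely many rational numbers $t$, chosen before $n$. The difficulty is to prove that the image stays large for all $n$, when all we know is the action of a fixed finite list of decomposition groups.

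There are three steps.
\begin{enumerate}
\item At primes dividing the numerator or denominator of $t$, the representation breaks into cyclotomic blocks. We give the two sets of blocks interlacing orders of magnitude (Lemma \ref{blocks}). An invariant subspace must then occupy the same fraction of every large block.
\item One block is independent of $n$, up to a twist. Prescribing Frobenius on it forces that fraction to be $0$ or $1$ (Lemma \ref{key}).
\item The remaining constituents have bounded dimension. We exclude them by making the bounded parts at $t=0$ and $t=\infty$ numerically incompatible (Lemma \ref{small}).
\end{enumerate}
The first two steps use only dimensions of locally invariant subspaces, and so they also yield primitivity.

Several ideas are borrowed. Forcing a large image by metacyclic decomposition groups at auxiliary primes is the method of \cite{KW}, \cite{Wi} and \cite{KLS}, and our fixed monodromy group is a variant of the groups of type $(n,p)$ of \cite{KLS}. Anni and Dokchitser \cite{AD} prove irreducibility by comparing two partitions of the dimension, which they obtain from Goldbach decompositions. Convolving with a finite local system to produce the field $\F_q$, and computing determinants by Laumon's product formula, are techniques of Dettweiler and Reiter \cite{DR1}, \cite{DR2}. For the ramification of hypergeometric motives, see \cite{RRV}.

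The theorem says nothing about a fixed rank, so the question in \cite{KLS} of controlling $k$ in Theorem \ref{kls} is not answered here. We do not treat orthogonal groups, or symplectic groups in characteristic $2$. The set $S$ is very large. The proof uses the classification of finite simple groups, through Theorem \ref{recognition}.

Section \ref{groups} contains the group theory. In Section \ref{prelim} we choose all the data that do not depend on $n$. Section \ref{sheaves} constructs the sheaves and computes their local monodromy and determinant. Section \ref{proofs} proves Theorem \ref{main}.

\section{Some facts on linear groups}\label{groups}

Write $q=\ell^k$. We treat three cases together.
\begin{itemize}
\item[(L)] $F=\F_q$ and $G_n=\SL_n(\F_q)$.
\item[(U)] $F=\F_{q^2}$ and $G_n=\SU_n(\F_q)$.
\item[(S)] $F=\F_q$ with $q$ odd, and $G_n=\Sp_n(\F_q)$ with $n$ even.
\end{itemize}
A space, representation or sheaf over $F$ is \emph{of the given type} if it carries a non-degenerate invariant form which is Hermitian in case (U) and alternating in case (S). There is no condition in case (L).

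Let $\cE$ be the group of maps $x\mapsto x^{\pm\ell^i}$ $(i\in\Z)$ of $\Fbar^\times$. It acts on representations over $\Fbar$ by Frobenius twist and duality. Let $\cE_0$ be the subgroup generated by $x^q$ in case (L), by $x^{-q}$ in case (U), and by $x^q$ and $x^{-1}$ in case (S). It fixes every representation of the given type. We write $G^\infty$ for the last term of the derived series of a finite group $G$.

\begin{theorem}[\cite{HLS}; {\cite[Theorem 7.1]{GS}}]\label{recognition}
For every $c$ there is an integer $n(c)$ with the following property. Let $n\ge n(c)$, and let $G\subset\GL_n(\Fbar)$ be finite, irreducible, primitive and tensor-indecomposable. Suppose that $0<\rk(g-1)\le c$ for some $g\in G$. Then $G^\infty$ is a group $\SL_n$, $\SU_n$, $\Sp_n$ or $\Omega_n$ over a finite subfield, in its natural representation, or an alternating group on its fully deleted permutation module.
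\end{theorem}

We take $n(c)>c^2+100$. Tensor-indecomposability is then automatic if $g$ has a simple eigenvalue. Indeed, if $g=g_1\otimes g_2$, neither factor can be scalar, and so $\rk(g-1)\ge\sqrt n$.

The stabilizer in $\cE$ of the natural representation is generated by $x^{\ell^a}$ for $\SL_n(\F_{\ell^a})$, by $x^{-\ell^a}$ for $\SU_n(\F_{\ell^a})$, and by $x^{\ell^a}$ and $x^{-1}$ for $\Sp_n$ and $\Omega_n$ over $\F_{\ell^a}$. For an alternating group it is all of $\cE$. We compute stabilizers as follows.

\begin{lemma}\label{twist}
Let $V,V'$ be $n$-dimensional representations of $G$ over $\Fbar$, irreducible on $G^\infty$. Suppose $g\in G$ has the eigenvalue $1$ with multiplicity $>n/2$ on both. If $\epsilon\in\cE$ and $V^\epsilon\simeq V'$ on $G^\infty$, then $\epsilon$ carries the eigenvalues of $g$ on $V$ to those on $V'$.
\end{lemma}

\begin{proof}
By Schur's lemma $V^\epsilon\simeq V'\otimes\eta$ for a character $\eta$ of $G$. The multiplicities force $\eta(g)=1$.
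\end{proof}

Next we recall the middle convolution in the matrix form of \cite{DR1}. Let $g_1,\dots,g_h$ generate a finite irreducible subgroup of $\GL(U)$, where $U$ is an $\Fbar$-space of dimension $>1$. Let $\lambda\in\Fbar^\times$ have odd prime order $p$ not dividing the order of this group. Put $E_i=(g_i-1)U$ and $W=\bigoplus E_i$. For $w=(w_i)\in W$ put $s_i=\lambda\sum_{j\le i}w_j+\sum_{j>i}w_j\in U$, and define $\gamma_i\in\GL(W)$ by
$$(\gamma_i-1)w=g_is_i-s_{i-1}\in E_i\subset W.$$
Thus $\gamma_i-1$ is $\lambda g_i-1$ on $E_i$, and is a non-zero multiple of $g_i-1\colon E_j\to E_i$ on $E_j$ for $j\ne i$. In particular $W=E_i\oplus\ker(\gamma_i-1)$.

\begin{lemma}\label{mc}
The $\gamma_i$ generate an irreducible primitive group.
\end{lemma}

\begin{proof}
If $w$ is fixed by all $\gamma_i$, then $s_0=g_1\cdots g_hs_h=\lambda g_1\cdots g_hs_0$. Hence all $s_i$ vanish and $w=0$. So for a non-zero invariant subspace $W'$, the spaces $W'_i=(\gamma_i-1)W'=W'\cap E_i$ are not all zero. We have $(g_i-1)W'_j\subset W'_i$ for all $i,j$. The sum of the $W'_j$ in $U$ is therefore $U$, and $W'_i=E_i$ for all $i$.

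Suppose the group permutes the summands of a decomposition of $W$. The $p$-part of $\gamma_i$ is $\lambda$ on $E_i$ and $1$ on $\ker(\gamma_i-1)$. Having only two eigenvalues, it preserves each summand $Y$, so
$$Y=(Y\cap E_i)\oplus(Y\cap\ker(\gamma_i-1)).$$
If $\gamma_i$ moves $Y$, then $Y\subset E_i$, and then every other $\gamma_j$ is trivial on $Y$. The summands moved by $\gamma_i$ thus span a proper invariant subspace, so there are none.
\end{proof}

For an odd prime $p\ne\ell$ put $A_p=F[z]/\Phi_p(z)$. In cases (U) and (S) we give $A_p$ the involution which inverts $z$ and is $x\mapsto x^q$ on $F$. It is non-trivial on every field factor that it preserves. Hence every fixed unit is a norm, and a free $A_p$-module has only one non-degenerate Hermitian form up to isomorphism.

Let $B$ be a free $A_p$-module of even rank $d>100$, with such a form in cases (U) and (S), and let $C$ be its automorphism group. It is a product of groups $\GL_d$ or $\GU_d$ over finite fields, one for each $\cE_0$-orbit of primitive $p$th roots of unity. Write $C'$ for its derived group. For $a\in\{5,7\}$, let $\Pi_a$ be the partition $(a,d-a)$ in cases (L) and (U), and $(a,a,d-2a)$ in case (S). The only common subsums of $\Pi_5$ and $\Pi_7$ are $0$ and $d$.

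\begin{lemma}\label{semilinear}
There is an odd integer $D$, depending only on $q$ and $d$, such that the following holds if $p\equiv5\pmod 8$ and $p\equiv-1\pmod D$. Let $\sigma\colon B\to B$ be an $F$-linear bijection which is semilinear for an automorphism $z\mapsto z^b$ of order $p-1$, and which preserves the form, if any, up to this automorphism and a unit. Then for $a\in\{5,7\}$ there are $\sigma_a\in C'\sigma$ and a decomposition $B=\bigoplus B^{(i)}$ into free $A_p$-modules with ranks $\Pi_a$ such that:
\begin{enumerate}
\item the subspaces stable under $z$ and $\sigma_a$ are the sums of some of the $B^{(i)}$;
\item every $F$-linear map commuting with $z$ and $\sigma_a$ preserves each $B^{(i)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y$ be a $d$-dimensional space of the given type. By Zsigmondy's theorem it has an isometry $y$ with distinct eigenvalues whose irreducible constituents $Y_i$ have dimensions $\Pi_a$, and which has odd prime order on each $Y_i$. In case (S) the two constituents of dimension $a$ are dual isotropic subspaces. Let $D$ be the product of the odd primes dividing the order of $y$ or a part of $\Pi_a$, for $a=5$ or $7$. No part of $\Pi_a$ divides $p-1$. So the order of $y$ is prime to $|A_p^\times|$, hence to $|C/C'|$. It is also prime to $p-1$.

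Identify $B$ with $A_p\otimes_FY$, the form being extended from $Y$ and, in case (S), multiplied by $z-z^{-1}$. Let $\theta$ act by $z\mapsto z^b$ on the first factor. Then $\sigma\in A_p^\times C\theta$. The centralizer $Z$ of $y$ in $C$ is a maximal torus, so it maps onto $C/C'$. Choose $\tau\in Z$, of order prime to that of $y$, and $\sigma_a\in C'\sigma$, such that $y\tau\theta\in A_p^\times\sigma_a$.

The element $\theta$ has order $p-1$, commutes with $y$ and normalizes $Z$. Thus $\tau\theta$ commutes with $y$ and has order prime to that of $y$, so $y$ is a power of $y\tau\theta$. The algebra generated by $z$ and $\sigma_a$ therefore contains $y$. Put $B^{(i)}=A_p\otimes Y_i$. Assertion (2) follows. Over the field by which $F[y]$ acts on it, $B^{(i)}$ has dimension $p-1$, and $\sigma_a$ permutes the $p-1$ distinct eigenvalues of $z$ transitively. So $B^{(i)}$ is irreducible, which gives (1).
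\end{proof}

\section{Preparations for the proof of Theorem \ref{main}}\label{prelim}

A lisse sheaf on a dense open subset of a curve is extended to the curve by direct image. Its \emph{drop} at a point is the codimension of the inertia invariants. Put $M=4(q^2-1)$.

\subsection{A metacyclic local system}

Choose a prime $\kappa\equiv3\pmod4$, larger than $M$, such that $j\kappa+1$ is composite for $1\le j\le40M$. Dirichlet's theorem and the Chinese remainder theorem provide one. Put $c=\kappa$ in cases (L) and (U), and $c=2\kappa$ in case (S).

Identify the natural module of $G_c$ with the extension of $F$ of degree $c$. Multiplication by roots of unity gives a cyclic subgroup $T\subset G_c$, of order
$$\frac{q^\kappa-1}{q-1},\qquad\frac{q^\kappa+1}{q+1},\qquad q^\kappa+1$$
in the three cases. It is normalized by the field automorphism of order $\kappa$. In case (S) it is also inverted by the element $x\mapsto\omega x^{q^\kappa}$ of order $4$, where $\omega\in\F_{q^2}$ has norm $-1$. These elements generate a cyclic group $H\subset G_c$ of order $\kappa$ or $4\kappa$, which permutes the eigenlines of $T$ transitively. So $\Gamma=TH$ is absolutely irreducible, and its order is prime to $\ell$.

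\begin{lemma}\label{Xi}
Let $\Xi$ be the set of the $c$ eigenvalues of a generator of $T$. Its stabilizer in $\cE$ is $\cE_0$.
\end{lemma}

\begin{proof}
The set $\Xi$ is the $\cE_0$-orbit of a root of unity $\zeta$ of order $|T|$. Suppose $x\mapsto x^{\pm\ell^i}$ preserves it. After multiplying by an element of $\cE_0$, we may assume that it fixes $\zeta$. One of $x^{q^\kappa}$ and $x^{-q^\kappa}$ lies in $\cE_0$ and fixes $\zeta$, so we may also assume $|i|\le k\kappa/2$. Since $|T|>q^{\kappa/2}+1$, the map is now the identity.
\end{proof}

Fix a prime $r$ dividing $(q^\kappa-1)/(q-1)$ in case (L), and $(q^\kappa+1)/(q+1)$ otherwise. Then $q$, respectively $-q$, has order $\kappa$ modulo $r$. Hence $r\equiv1\pmod\kappa$, and
\begin{equation}\label{rlarge}
(r-1)/4>4Mc.
\end{equation}
Moreover $|T|$ and $|F|^c-1$ are divisible by the same power of $r$. Put
$$\psi(x)=\int_0^xy^{r-3}(y-1)^2\,dy.$$
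This polynomial has prime degree $r$, and its finite branch cycles are an $(r-2)$-cycle and a $3$-cycle. So its geometric monodromy group is the alternating group $\mathfrak A_r$. The discriminant of $\psi(x)-s$ is $(-1)^{(r-1)/2}r$ times a square in $\Q(s)$.

\begin{lemma}\label{seed}
There is a sheaf $\cG$ of rank $c$ over $F$ on $\PP^1_\Q$, lisse at $\infty$, with the following properties.
\begin{enumerate}
\item Its arithmetic and geometric monodromy groups are both $\Gamma$, and its inertia group at some point $b$ is $T$.
\item The sheaf $\cG'=\psi_*\cG$ has geometric monodromy group $\Gamma\wr\mathfrak A_r$. Its local monodromy at $\psi(b)$ is that of $\cG$ at $b$ plus a trivial summand.
\item The sum $d$ of the drops of $\cG'$ at the points of $\A^1(\overline\Q)$ satisfies $d\ge n(c)$, $d\equiv4\pmod8$ and $\kappa\nmid d$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $N\ge3$ there is a regular $\Z/N\Z$-cover of $\PP^1_\Q$, totally ramified at the primitive $N$th roots of unity and unramified elsewhere \cite[I.5.1]{MM}. Let $\theta_N$ be its character. Using $N=\kappa$, and also $N=4$ in case (S), we obtain a regular $H$-cover $Y\to\PP^1$. We twist it so that $Y$ has a rational point.

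Take general functions $h_1,h_2\in\Q(Y)$ of large degrees, congruent to $0$ and $-1$ modulo $8$ respectively. Consider the $T$-valued character $h_1^*\theta_{|T|}+h_2^*\theta_r$. It is ramified at
$$\beta=\varphi(|T|)\deg h_1+(r-1)\deg h_2$$
points of $Y$, which lie in distinct unramified fibers over $\A^1$. By induction it gives a homomorphism from the Galois group of $\Q(x)$ to $T\wr H$. Composing with the natural map $T\wr H\to TH$ defines $\cG$. At the $\beta$ new branch points inertia is $T$ or its subgroup of order $r$, and the drop is $c$. This proves (1). There are also $\kappa-1$ points with inertia of order $\kappa$ and drop $c-c/\kappa$, and in case (S) two points with inertia of order $4$ and drop $c$.

After a translation of $\cG$, its branch points have distinct images under $\psi$, none of them a critical value. The inertia groups at these images lie in single factors of the base of $\Gamma\wr\mathfrak A_r$, and (2) follows. Finally, $d$ is the total drop of $\cG$ plus $c(r-1)$. So $d$ equals $c(\beta+r-1)$ plus $(\kappa-1)^2$ in cases (L) and (U), and plus $2(\kappa-1)^2+4\kappa$ in case (S). As $8$ divides $\beta+r-1$, we get (3).
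\end{proof}

Let $X'\subset\A^1_\Q$ be the open set on which $\cG'$ is lisse. For an odd prime $p\ne\ell$, let $\cK_p$ be the direct image of $F$ under the $p$th power map of $\Gm$, modulo the constants. Geometrically it is free of rank one over $A_p$, with $z$ acting as a deck transformation. The spaces
$$B_p(s)=H^1_c\bigl(\A^1_{\overline\Q}\smallsetminus\{s\},\ \cG'\otimes\cK_p(y-s)\bigr)$$
form a lisse sheaf $\cB_p$ on $X'$. They are free of rank $d$ over $A_p$, and $\pi_1(X')$ acts semilinearly through the cyclotomic character.

Suppose $p\nmid|\Gamma\wr\mathfrak A_r|$. In cases (U) and (S), Poincar\'e duality gives an $A_p$-valued form on $B_p(s)$, preserved up to units. We make it Hermitian by multiplying by $z-z^{-1}$ if necessary. The geometric monodromy group then lies in the group $C$ of Section \ref{groups}.

\begin{lemma}\label{big}
For such $p$, the geometric monodromy group $G$ of $\cB_p$ contains $C'$.
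\end{lemma}

\begin{proof}
Over $\Fbar$, the eigenspaces of $z$ are the middle convolutions $W_\lambda$ of $\cG'$, with $\lambda$ running over the primitive $p$th roots of unity. Their monodromy is given by the matrices of Lemma \ref{mc}; see \cite{DR1}, \cite{De}. The local monodromy $g$ at $\psi(b)$ satisfies $\rk(g-1)=c$ on $W_\lambda$, and its eigenvalues other than $1$ are $\lambda\Xi$. So Theorem \ref{recognition} applies to each $W_\lambda$.

By Lemmas \ref{twist} and \ref{Xi}, an isomorphism $W_\lambda^\epsilon\simeq W_{\lambda'}$ on $G^\infty$ forces $\epsilon\in\cE_0$ and $\lambda'=\lambda^\epsilon$. Conversely these conditions give an isomorphism on $C'$. In particular $W_\lambda$ is not self-dual, and it has the same stabilizer in $\cE$ for $G^\infty$ as for $C'$. Thus $G^\infty$ maps onto each quasi-simple factor of $C'$. Isomorphisms between these factors act on natural modules through $\cE$, so no two factors are linked. Goursat's lemma gives $G^\infty=C'$.
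\end{proof}

\subsection{Two ways of writing an integer}

Call four primes $r_1<\dots<r_4$ \emph{admissible} if
$$r_i\equiv-1\pmod{4\textstyle\prod_{j<i}r_j(r_j-1)}\qquad(1\le i\le4).$$
A \emph{block order} is an integer $r_1^ar_2^b$ or $r_3^ar_4^b$ with $a,b\ge1$. An integer which is a primitive root modulo each $r_i^2$ has order $\varphi(N)/2$ modulo every block order $N$.

\begin{lemma}\label{blocks}
Fix admissible primes, real numbers $\Lambda\ge100$ and $K>0$, and non-negative multiples $m_0,m_\infty$ of $4$. Every sufficiently large multiple $m$ of $4$ can be written as
\begin{equation}\label{twoways}
m=m_0+\sum_{i=1}^{h+1}\mu_i\varphi(N_i)=m_\infty+\sum_{i=1}^{h+1}\mu'_i\varphi(N'_i),
\end{equation}
with pairwise distinct block orders $N_i,N_i'$ and positive integers $\mu_i,\mu_i'$ equal to $1$ for $i\le h$, so that the following holds. In the sequence
$$N'_1,\ N'_2,\ N_2,\ N'_3,\ N_3,\ \dots,\ N'_{h+1},\ N_{h+1},$$
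the value of $\varphi$ at each term is at least $\Lambda/4$ times the summand of \eqref{twoways} belonging to the next term, and $\varphi(N_{h+1})\ge K$.
\end{lemma}

\begin{proof}
The ratios of consecutive elements of $\cD=\{r_1^ar_2^b:a,b\ge0\}$ tend to $1$. Choose $R_*\ge1$ such that, for $R\ge R_*$, the set $\cD$ meets every subinterval of $[R/2,R]$ of length $R/\Lambda^4$. Choose $W=\varphi(r_1^ar_2)\ge K$. Then choose $W'=\varphi(r_1^{a'}r_2)\ge\Lambda W$ so large that, for $R\ge W'/W$, the set $\cD$ meets every subinterval of $[R/2,R]$ of length $R/(2R_*\Lambda^5)$. The elements of $W\cD$ and $W'\cD$ are values of $\varphi$ at block orders. Let $\cD_1$ be the set of $\varphi(r_3^ar_4^b)$ with $a\equiv b\equiv1\pmod{\varphi(W')}$. Its consecutive ratios also tend to $1$. Its elements are congruent modulo $W'$ to $(r_3-1)(r_4-1)$, whose greatest common divisor with $W$, and with $W'$, is $4$.

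Put
$$\rho'_i=R_*W'\Lambda^{2(h-i)}\ \ (i\le h),\qquad \rho_i=\rho'_i/\Lambda\ \ (i<h),\qquad\rho_h=W'/\Lambda,$$
with $h$ determined by $\Lambda^2\rho'_1\le m<\Lambda^4\rho'_1$. Starting from $m-m_\infty$, subtract $\varphi(N'_1),\dots,\varphi(N'_h)$ in turn, so that the $i$th remainder lies in $[\rho'_i,2\rho'_i]$. Take the first few terms from $\cD_1$, until the remainder is divisible by $W'$. This needs fewer than $W'$ steps, so it is possible for large $m$. Take the other terms from $W'\cD$, as the choice of $R_*$ allows. The last remainder is $\mu'_{h+1}W'$, and we put $N'_{h+1}=r_1^{a'}r_2$. Do the same for $m-m_0$, with $\rho_i$ and $W$ in place of $\rho_i'$ and $W'$. The choice of $W'$ allows this.

For $2\le i\le h$ we have $\varphi(N'_i)\in[\rho'_{i-1}/2,2\rho'_{i-1}]$ and $\varphi(N_i)\in[\rho_{i-1}/2,2\rho_{i-1}]$. The last two summands are at most $2\rho'_h$ and $2\rho_h$. Also $\varphi(N_1)>\varphi(N'_1)\ge m/2$ for large $m$. The inequalities and the distinctness follow.
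\end{proof}

\subsection{Choice of the auxiliary data}\label{data}

Fix a prime
$$p\equiv-1\pmod{Md\kappa r(r-1)},\qquad p-1>4Mr(d+c).$$
Let $u=u_0p^{2j}$, where $j\ge0$ and $u_0$ is a power of $2$ dividing $4M$. Let $Q\in\Z[X]$ be the product of the $\Phi_e$ over those $e\mid ru$ such that $r\mid e$ or the exponent of $p$ in $e$ is odd. Then
$$\nu:=ru-\deg Q=u_0\Bigl(1+\sum_{i=1}^j\varphi(p^{2i})\Bigr)\equiv u_0(1+2j)\pmod{Md}.$$
As $d\equiv4\pmod 8$ and $\kappa\nmid Md$, finitely many pairs $(u_0,j)$ make $c\nu$ run through all classes modulo $Md$, or all even classes in case (S). So it suffices to fix $(u_0,j)$ and to find one finite set $S$ which works for
\begin{equation}\label{rank}
n=md+c\nu,\qquad m\equiv0\pmod M,\quad m\text{ large}.
\end{equation}

We choose distinct primes $p_0,\dots,p_3$ and an integer $J$ in the following order. Put $C_0=(d+c)ru$.
\begin{itemize}
\item Take $p_0>C_0+1$ with $\deg Q+p_0-1\equiv0\pmod4$. Put $C_1=C_0+dp_0$.
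\item Take $p_1,p_2>C_1+1$, both $\equiv1\pmod4$, and $J>C_1$ prime to $\ell$. Put $C_2=C_0+d(p_1+Jp_2)$.
\item Take $p_3>8C_2+1$ satisfying the congruences of Lemma \ref{semilinear}, and sufficiently large.
\end{itemize}

We claim that $\pi_1(X')$ has elements with the following five behaviors. Congruences refer to the cyclotomic character.
\begin{itemize}
\item[$(v_a)$] For $a=5$ or $7$: trivial on $\cB_{p_0}$, a primitive root modulo $p_3$, and acting on $\cB_{p_3}$ as an element $\sigma_a$ of Lemma \ref{semilinear}.
\item[$(v_\infty)$] Trivial on $\cB_{p_1}$.
\item[$(w_\infty)$] A primitive root modulo $p^2$, $p_1$ and $p_2$.
\item[$(w_0)$] A primitive root modulo $p^2$, $p_0$ and $p_3$, and of order $(r-1)/2$ modulo $r$. It permutes the $r$ summands $\cG_\xi$ of the stalk of $\cG'$ cyclically, and its $r$th power acts on them as a generator of $T$.
\end{itemize}
The kernel of $\pi_1(X')$ on $\cB_{p_0}$ is open. For large $p_3$ it therefore contains a primitive root modulo $p_3$. By Lemma \ref{big} its image on $\cB_{p_3}$ also contains $C'$, since $C'$ has no small non-trivial quotient. This gives $(v_a)$. The conditions $(v_\infty)$ and $(w_\infty)$ can plainly be met. An element satisfying the congruences of $(w_0)$ is a square modulo $r$. By the formula for the discriminant of $\psi$, it acts on $\cG'$ through $\Gamma\wr\mathfrak A_r$, so we can correct it by a geometric element.

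By Hilbert's irreducibility theorem, choose $s\in X'(\Q)$ such that $G_\Q$ has elements with all five behaviors on the stalks at $s$. Put
$$f(x)=(\psi(x)-s)^u.$$
Avoiding finitely many $s$, we may assume that $f$ takes distinct values at $0$, $1$ and the branch points of $\cG$. Let $\Delta\in\Q[t]$ be the monic polynomial with these values as roots. Choose admissible primes $r_i>p_3$, unramified in the number field in which the five conditions are read.

Let $S_0$ consist of the primes dividing $2\ell rpp_0p_1p_2p_3r_1r_2r_3r_4$ and the primes of bad reduction of the data so far. The latter are those at which the cover defining $\cG$ or the map $\psi$ has bad reduction, or at which two of the following meet: on the $x$-line, the branch points of $\cG$, the zeros of $f$, and $0,1,\infty$; on the $t$-line, the roots of $\Delta$, and $0,\infty$.

By the \v Cebotarev density theorem, choose distinct primes
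$$v_5,\ v_7,\ v_\infty,\ w_0,\ w_\infty\notin S_0$$
whose Frobenius elements behave as their names indicate, and which are primitive roots modulo each $r_i^2$. None of these choices depends on $m$.

Now let $m$ be as in \eqref{rank}. Apply Lemma \ref{blocks} with $\Lambda=100d$, $K=\Lambda p_3$, $m_0=\deg(Q\Phi_{p_0}\Phi_{p_3})$ and $m_\infty=\deg(\Phi_{p_1}\Phi_{p_2}^J)$. Put
$$P_0=Q\,\Phi_{p_0}\Phi_{p_3}\prod_i\Phi_{N_i}^{\mu_i},\qquad P_\infty=\Phi_{p_1}\Phi_{p_2}^J\prod_i\Phi_{N'_i}^{\mu'_i}.$$
These polynomials have degree $m$ and constant term $1$, and they are coprime modulo $\ell$. The orders of their roots involve only primes in $S_0$.

\section{Convolving with a hypergeometric sheaf}\label{sheaves}

\subsection{Hypergeometric sheaves}

The following is well known. We include a proof because the control of ramification is essential.

\begin{lemma}\label{hyp}
There is a lisse $\Z_\ell$-sheaf $\cH$, free of rank $m$, on $\PP^1\smallsetminus\{0,1,\infty\}$ over $\Z[1/S_0]$, with a perfect alternating pairing into $\Z_\ell(1)$. Its local monodromy at $0$ and $\infty$ is given by the companion matrices of $P_0$ and $P_\infty$. At $1$ it is a transvection, non-trivial modulo $\ell$.
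\end{lemma}

\begin{proof}
The two companion matrices define a representation of the geometric fundamental group with these local monodromies. It is absolutely irreducible, even modulo $\ell$, since $P_0$ and $P_\infty$ are coprime. By Levelt's theorem \cite[Theorem 3.5]{BH} it is determined by $P_0$ and $P_\infty$ among representations with a pseudo-reflection at $1$. Hence it is isomorphic to its dual and to its $G_\Q$-conjugates. The duality is alternating because there is a transvection, and it can be scaled to be perfect by irreducibility modulo $\ell$.

Split the fundamental group over $\Q$ by the unit tangent vector at $1$. Each $\sigma\in G_\Q$ then acts by an intertwining operator, defined up to a scalar, which preserves the image of $\gamma_1-1$. Here $\gamma_1$ is the transvection. Normalize the operator to act on this line by the cyclotomic character $\chi(\sigma)$. This defines $\cH$ over $\Q$. The relation $\sigma\gamma_1\sigma^{-1}=\gamma_1^{\chi(\sigma)}$ shows that $\sigma$ multiplies the pairing by $\chi(\sigma)$.

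Let $v\notin S_0$. Over $\overline\F_v$ there is a tame hypergeometric sheaf with the same local data \cite[Theorem 8.4.2]{Ka}. By rigidity, our geometric representation factors through the tame fundamental group in characteristic $v$. The inertia group at $v$, embedded by the unit tangent vector, maps trivially to that group. So it acts on $\cH$ by scalars, and these are trivial by our normalization.
\end{proof}

\subsection{Local monodromy of the convolution}

Put $U=\PP^1\smallsetminus f^{-1}\{0,\infty\}$. Extend $\cH$ across $1$, pull it back to $U\times\Gm$ by $(x,t)\mapsto t/f(x)$, and take the direct image on $\PP^1\times\Gm$. Call the result $\cF$. We study the sheaf $\cV=R^1\mathrm{pr}_{2*}(\cG\otimes\cF)$, with stalks
$$V_t=H^1(\PP^1_{\overline\Q},\cG\otimes\cF_t).$$
Let $\gamma_0,\gamma_\infty$ be generators of its local monodromy at $t=0,\infty$.

\begin{prop}\label{local}
The sheaf $\cV$ is lisse on $\mathrm{Spec}\,\Z[1/S_0][t,1/t\Delta]$, of the given type, and of rank $n=md+c\nu$. It has the following properties.
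\begin{enumerate}
\item Its local monodromy $g$ at $f(b)$ satisfies $\rk(g-1)=c$, and the eigenvalues of $g$ other than $1$ are those of a generator of $T$.
\item The characteristic polynomials of $\gamma_0$ and $\gamma_\infty$ are
$$P_0^d\,Q^{-c}\,(X^u-1)^{cr}\qquad\text{and}\qquad P_\infty^d\,Q^{-c}\,(X^{ru}-1)^c.$$
Moreover $\gamma_\infty$ has a Jordan block of size $J$.
\item Let $i\in\{0,3\}$. As a module for the Galois group of $\Q((t))$, the kernel of $\Phi_{p_i}(\gamma_0)$ is the tensor product over $A_{p_i}$ of $B_{p_i}(s)$ and a semilinear module of rank one, and $\gamma_0$ acts on it as a power of $z$. The same holds at $\infty$ for $i=1$.
\item At $0$, the eigenvalues of $\gamma_0$ which are not roots of $P_0$ occur only in a Galois-equivariant quotient $\bigoplus_{\psi(\xi)=s}\cG_\xi\otimes L_\xi$. Here $L_\xi$ is a $\Z_\ell$-representation of the stabilizer of $\xi$, on which $\gamma_0$ has characteristic polynomial $X^u-1$.
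\end{enumerate}
\end{prop}

\begin{proof}
Over the indicated base, the singular points of $\cG$ and of $\cF_t$ form disjoint finite \'etale divisors, along which the sheaves are tame. So the higher direct images are lisse and commute with base change \cite[Expos\'e XIII]{SGA7}. The inertia groups of $\cG$ generate $\Gamma$ and act trivially on $\cF_t$, so $H^0$ and $H^2$ vanish. The form on $V_t$ comes from Poincar\'e duality. It has the same type as the form on $\cG$, because the pairing on $\cF_t$ is alternating with values in $\Z_\ell(1)$.

The sheaf $\cF_t$ has drop $1$ at each of the $ru$ points where $f=t$, drop $m$ at each of the $r$ zeros of $f$, and drop $m-\deg Q$ at $\infty$. The same holds modulo $\ell$. The Euler characteristic formula gives
$$n=m\bigl(d-c(r-1)\bigr)+c(ru+rm+m-\deg Q)-2cm=md+c\nu.$$

(1) Near $1$, the sheaf $\cH$ is an extension, by a constant sheaf, of the constant sheaf of rank one extended by zero. As $t$ approaches $f(b)$, one solution $x_t$ of $f(x)=t$ approaches $b$. The vanishing cycles are therefore $\cG_{x_t}/\cG_b=\cG_{x_t}$, placed in degree one. So $V_t$ is an extension of $\cG_{x_t}$ by a trivial module for the local monodromy.

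(2)--(4) We compute the nearby cycles of $\cG\otimes\cF$ on $\PP^1$ at $t=0$. Let $\cK$ be the lisse sheaf on $\Gm$ over $\Q$ which agrees with $\cH$ over $\Q((t))$. Along $U\times\{0\}$ we may replace $\cF$ by $\cK(t/f)$. The stalk at $x=\infty$ is $\cG_\infty\otimes I$, in degree zero, where $I$ is the space of invariants of the $ru$th power of the monodromy of $\cK$. On $I$ the characteristic polynomial of $\gamma_0$ is $Q$.

Near a zero $\xi$ of $f$, choose a coordinate with $f=x^u$. Rescaling $x$ by $t^{1/u}$ identifies the stalk of the nearby cycles of $\cF$ with the cohomology of $\A^1$ with coefficients in $\cH(x^{-u})$, extended by zero at $0$. The element $\gamma_0$ acts by a rotation of order $u$. For each Kummer sheaf $\eta$, the extension by zero of $\cH(1/y)\otimes\eta$ has cohomology on $\A^1$ of dimension one, in degree one. This holds in characteristic zero and modulo $\ell$. So the stalk is a lattice $L_\xi$, in degree one, with characteristic polynomial $X^u-1$. We obtain a Galois-equivariant exact sequence
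$$0\to\cG_\infty\otimes I\to H^1_c\bigl(U,\cG\otimes\cK(t/f)\bigr)\to V_t\to\bigoplus_\xi\cG_\xi\otimes L_\xi\to0.$$

The second term equals $H^1_c\bigl(\A^1\smallsetminus\{s\},\cG'\otimes\cK(t(y-s)^{-u})\bigr)$. This is an exact functor of $\cK$ which multiplies ranks by $d$, and $\gamma_0$ acts through the monodromy of $\cK$. That proves (4) and the first formula in (2). The $\Phi_{p_i}$-part of $\cK\otimes F$ is $\cK_{p_i}$ twisted by a semilinear $G_\Q$-module of rank one. As $p_i\nmid u$, we get (3) at $0$.

At $t=\infty$ use the sheaf $\cK'$ which agrees with $\cH$ at $\infty$. Now the zeros of $f$ contribute nothing. The disc about $x=\infty$ contributes $\cG_\infty\otimes L$ in degree one. The lattice $L$ is computed like $L_\xi$, with $ru$ in place of $u$, and then divided by the stalk $I$. So its characteristic polynomial is $(X^{ru}-1)/Q$, and
$$0\to H^1_c\bigl(U,\cG\otimes\cK'(t/f)\bigr)\to V_t\to\cG_\infty\otimes L\to0$$
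is exact. This gives the second formula in (2), and (3) at $\infty$. The $\Phi_{p_2}$-part of $\cK'\otimes F$ is free of rank one over $F[X]/\Phi_{p_2}^J$. By exactness its cohomology is free over this ring, which gives the Jordan block.
\end{proof}

\subsection{The determinant}

\begin{prop}\label{det}
In cases (L) and (U), $\det\cV$ is the reduction modulo $\ell$ of the quadratic character attached to $\sqrt{\alpha t^{u-1}}$, for some $S_0$-unit $\alpha$ which may depend on $m$.
\end{prop}

\begin{proof}
Since $\ell\nmid|\Gamma|$, the sheaf $\cG$ lifts to the Witt vectors of $F$, with trivial determinant. The drops do not change under reduction, so the cohomology of the lift of $\cG\otimes\cF_t$ is a lattice lifting $V_t$. We work with these lifts at a closed point $t$ of the base, whose residue field has $Nt$ elements.

For a sheaf $\mathcal A$ on $\PP^1$ put $\varepsilon(\mathcal A)=\det(-\Frob\mid R\Gamma(\mathcal A))^{-1}$. By Laumon's product formula \cite[3.2.1.1]{La}, this is $(Nt)^{\rk\mathcal A}$ times a product of local constants $\varepsilon_x(\mathcal A)$, formed with a fixed differential. If $\mathcal U$ is lisse at $x$, then $\varepsilon_x(\mathcal A\otimes\mathcal U)$ is $\varepsilon_x(\mathcal A)^{\rk\mathcal U}$ times an integral power of $\det(\Frob_x\mid\mathcal U)$ \cite[3.1.5.6]{La}. At every $x$, one of $\cG$ and $\cF_t$ is lisse. Their determinants are $1$ and $\Z_\ell(m/2)$. Hence, up to an integral power of $(Nt)^{m/2}$,
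$$\varepsilon(\cG\otimes\cF_t)\,\varepsilon(\Z_\ell)^{cm}=\varepsilon(\cG)^m\,\varepsilon(\cF_t)^c.$$
All factors are $\ell$-adic units, and $|F^\times|$ divides $m/2$. Also $n\equiv c\dim H^1(\cF_t)\pmod2$. So $\det\cV$ is the reduction of $\delta^c$, where $\delta=\det H^1(\PP^1,\cF_t)$. This cohomology group is orthogonal, so $\delta^2=1$, and $\delta^c=\delta$ since $c$ is odd.

At the critical values $f(0)$ and $f(1)$, the argument for Proposition \ref{local}(1) shows that the vanishing cycles of $\cF$ form the deleted permutation module of a cycle of odd length. So $\delta$ is lisse on $\Gm$. At $\infty$ the local monodromy on $H^1(\cF_t)$ has characteristic polynomial $P_\infty^{r-1}(X^{ru}-1)/Q$, and hence determinant $(-1)^{u-1}$. Thus $\delta$ is attached to $\sqrt{\alpha t^{u-1}}$ for some $\alpha\in\Q^\times$. Good reduction lets us take $\alpha$ to be an $S_0$-unit.
\end{proof}

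\section{Proof of Theorem \ref{main}}\label{proofs}

\subsection{The specialization}

Suppose $\ell$ is odd. For each of the finitely many classes $\alpha$ of $S_0$-units modulo squares, choose $t_\alpha\in\alpha\Q^{\times2}$ such that:
\begin{itemize}
\item $t_\alpha$ has valuation $2$ at $v_5,v_7,w_0$, and valuation $-2$ at $v_\infty,w_\infty$;
\item $t_\alpha-f(b)$ has valuation $1$ at a place above a further prime $v_*\notin S_0$ which splits completely in $\Q(b,\sqrt{\alpha f(b)})$.
\end{itemize}
If $\ell=2$, choose a single such number, with valuations $\pm1$ instead of $\pm2$ and no condition on its square class. Let $S$ be the union of $S_0$ and the primes at which some $t_\alpha$ or $\Delta(t_\alpha)$ is not a unit. This set is finite and independent of $m$.

Given $m$, take $t=t_\alpha$ with $\alpha$ as in Proposition \ref{det}; in case (S), take any $\alpha$. Then $V=V_t$ is a representation of $G_{\Q,S}$ of the given type. Let $G$ be its image. We will show that $G\supset G_n$.

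Let $D_v$ be a decomposition group at one of the five primes of \S\ref{data}, and let $\gamma$ be $\gamma_0$ or $\gamma_\infty$ accordingly. By Abhyankar's lemma, $D_v$ acts through the tame fundamental group of the punctured formal disc over $\Z_v$ at $0$ or $\infty$. So it preserves the structures of Proposition \ref{local}. Inertia acts through $\langle\gamma^2\rangle$ if $\ell$ is odd, and through $\langle\gamma\rangle$ if $\ell=2$. A Frobenius element conjugates $\gamma$ to $\gamma^v$. In the same way, inertia at $v_*$ supplies an element $g\in G$ as in Proposition \ref{local}(1).

For odd $N$ prime to $\ell$, let $V[N]$ be the part of $V$ on which the eigenvalues of $\gamma$ have order $N$ times a power of $2$. The action of Frobenius on eigenvalues shows that
\begin{equation}\label{orbit}
\begin{gathered}
\text{every $D_v$-subquotient of $V[N]$ has dimension}\\
\text{divisible by the order of $v$ modulo $N$.}
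\end{gathered}
\end{equation}
By Proposition \ref{local}(2), the parts $V[N]$ with $N\mid ru$ have total dimension at most $C_0$.

\subsection{Irreducibility}

\begin{lemma}\label{key}
Suppose that for each $v\in\{v_5,v_7,v_\infty\}$ there is a $D_v$-stable $F$-subspace of $V$ of dimension $e$. Then $e\le C_1$ or $e\ge n-C_1$.
\end{lemma}

\begin{proof}
Decompose the subspaces at $v_a$ and $v_\infty$ along the parts $V[N]$. This gives
$$e=\sum_ix_i\varphi(N_i)+x_*(p_3-1)+e_0=\sum_ix'_i\varphi(N'_i)+e_\infty.$$
Here $0\le e_0\le C_1$ and $0\le e_\infty\le C_2$. By \eqref{orbit}, the numbers $x_i\in[0,d\mu_i]$ and $x'_i\in[0,d\mu_i']$ lie in $\frac12\Z$. By Proposition \ref{local}(3), Frobenius at $v_a$ acts on $V[p_3]$ as an element of $A_{p_3}^\times\sigma_a$. So $x_*$ is a subsum of $\Pi_a$, by Lemma \ref{semilinear}.

Subtract $x_1$ times \eqref{twoways}. We obtain
\begin{multline*}
\Bigl|\sum_{i\ge1}(x'_i-x_1\mu'_i)\varphi(N'_i)-\sum_{i\ge2}(x_i-x_1\mu_i)\varphi(N_i)\\
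-(x_*-x_1)(p_3-1)\Bigr|\le2C_2.
\end{multline*}
Order the terms as in Lemma \ref{blocks}, with $p_3$ last. Each term is at most $d$ times the corresponding summand of \eqref{twoways} in absolute value, the summand for $p_3$ being $p_3-1$. Suppose the first non-zero term belongs to $N$. Its absolute value is at least $\varphi(N)/2$. The later terms add up to at most
$$d\varphi(N)\sum_{i\ge1}(4/\Lambda)^i<\varphi(N)/4,$$
and $2C_2<\varphi(N)/4$. This is impossible, so all terms vanish.

In particular $x_*=x_1=x'_1$. This holds for both values of $a$, so $x_1'$ is a subsum of $\Pi_5$ and of $\Pi_7$. Hence it is $0$ or $d$. In the first case $e=e_0\le C_1$, and in the second $n-e\le C_1$.
\end{proof}

\begin{lemma}\label{small}
Let $e\le C_1$. If $V$ has a $D_v$-subquotient of dimension $e$ for both $v=w_0$ and $v=w_\infty$, then $e=0$.
\end{lemma}

\begin{proof}
At $w_\infty$, the composition factors of the $V[N]$ with $N\nmid ru$ have dimension $>C_1$, by \eqref{orbit}. So only the factor $((X^{ru}-1)/Q)^c$ contributes. Therefore $e\le C_0$ and
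$$e=\sum_{i=0}^{2j}x_i\varphi(p^i),$$
with integers $0\le x_i\le cu_0$ which vanish for odd $i$. At $w_0$, the composition factors with $N\nmid ru$ have dimension $>C_0$. So
$$e=\sum_{i=0}^{2j}y_i\varphi(p^i),$$
where the $i$th term comes from $V[p^i]\oplus V[rp^i]$, and the $y_i$ are integers with $0\le y_i\le(d+c)ru_0<p-1$. Since $\sum_{l<i}\varphi(p^l)=\varphi(p^i)/(p-1)$, we have $x_i=y_i$ for all $i$. By \eqref{rlarge}, it suffices to show that, for even $i$, every $D_{w_0}$-composition factor of $V[p^i]\oplus V[rp^i]$ has dimension at least $(r-1)\varphi(p^i)/4$.

For $V[rp^i]$ this follows from \eqref{orbit}, because $(r-1)/2$ and $\varphi(p^i)$ have greatest common divisor at most $2$. For even $i$, the part $V[p^i]$ is a summand of $\bigoplus\cG_\xi\otimes L_\xi$, by Proposition \ref{local}(4). The element $\Frob_{w_0}^{r\varphi(u)}$ preserves each summand of this sum. On $L_\xi$ it commutes with $\gamma_0$, which has distinct eigenvalues in characteristic zero. So its eigenvalues on $L_\xi$ reduce into $\F_\ell(\mu_u)^\times$. This group has order prime to $r$, because $\kappa$ divides the order of $\ell$ modulo $r$ but does not divide $\varphi(u)$. On $\cG_\xi$ the same element is the $\varphi(u)$th power of a generator of $T$, and $r\nmid\varphi(u)$.

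Let $r^l$ be the exact power of $r$ dividing $|T|$, and hence $|F|^c-1$. We conclude that every eigenvalue of $\Frob_{w_0}$ on $V[p^i]$ has order divisible by $r^{l+1}$. Its degree over $F$ is then divisible by $r$. Together with \eqref{orbit}, this shows that every composition factor of $V[p^i]$ has dimension divisible by $r\varphi(p^i)$.
\end{proof}

If $V'$ is an $F[G]$-submodule of $V$, then $V'$ or $V/V'$ has dimension at most $C_1$ by Lemma \ref{key}, and is zero by Lemma \ref{small}. So $V$ is irreducible over $F$.

\subsection{Primitivity}

\begin{lemma}\label{jordan}
If $G$ permutes transitively the summands of a decomposition of $V\otimes\Fbar$, then they have dimension at least $J$.
\end{lemma}

\begin{proof}
Let $\upsilon\in G$ be the unipotent part of a generator of inertia at $v_\infty$. It has a Jordan block of size $J$, which is prime to $\ell$. On the sum of a non-trivial $\upsilon$-orbit of summands, all Jordan blocks have size divisible by $\ell$. So a block of size $J$ occurs in a summand fixed by $\upsilon$.
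\end{proof}

\begin{lemma}\label{normal}
The normal closure $R$ of $g$ in $G$ is absolutely irreducible on $V$.
\end{lemma}

\begin{proof}
Put $p'=p_0$ if $v\in\{v_5,v_7\}$, and $p'=p_1$ if $v=v_\infty$. Let $z$ be the $p'$-part of a generator of inertia at $v$, and put $B=(z-1)V=V[p']$. By Proposition \ref{local}(3) and the choice of $v$, the group $D_v$ acts on $B$ by polynomials in $z$.

The group $G$ permutes transitively the isotypic components $V_1,\dots,V_h$ of $V$ as an $F[R]$-module. Their dimension $e$ is at least $J>C_1>d$, by Lemma \ref{jordan}. If $z$ moved one of them, we would have $\dim B\ge(p'-1)e$, whereas $\dim B=(p'-1)d$. So $z$ preserves each $V_i$, and $B=\bigoplus(B\cap V_i)$. The group $D_v$ preserves each $B\cap V_i$, and hence every $V_i$ for which this intersection is non-zero. Lemma \ref{key} now gives $e\ge n-C_1$, so $h=1$ for large $n$. As $g$ has a simple eigenvalue, $V$ is an irreducible $F[R]$-module.

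Thus $E=\mathrm{End}_{F[R]}(V)$ is a field, normalized by $G$. Its degree over $F$ divides $\dim(g-1)V=c$. Take $v=v_5$. The element $z$ has prime order $p_0>c$, so it centralizes $E$, and $B$ is a non-zero $E$-subspace. The group $D_v$ acts $E$-linearly on $B$, so it centralizes $E$. By Lemma \ref{semilinear}(2), $E$ preserves a $D_v$-stable subspace of $V[p_3]$ of dimension $5(p_3-1)$ over $F$. By \eqref{orbit}, applied over $E$, its dimension over $E$ is divisible by $p_3-1$. Hence $[E:F]$ divides $5$ as well as $c$, and $E=F$.
\end{proof}

Suppose $G$ permutes the summands of a decomposition of $V\otimes\Fbar$. It does so transitively, by Lemma \ref{normal}, so they have dimension at least $J>c$. Since $\rk(g-1)=c$, the conjugates of $g$ preserve every summand. By Lemma \ref{normal} there is only one summand. So $G$ is primitive.

\subsection{End of the proof}

Theorem \ref{recognition} applies to $G$ and $g$. By Lemmas \ref{twist} and \ref{Xi}, the stabilizer in $\cE$ of $V$ as a $G^\infty$-module is $\cE_0$. In cases (L) and (U) this gives $G^\infty=G_n$. In case (S), the orthogonal and alternating groups are excluded because $V$ carries an alternating form and $\ell$ is odd. So $G=G_n$ in case (S).

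It remains to consider the determinant $\delta$ of $V$ in cases (L) and (U). If $\ell=2$, it is trivial by Proposition \ref{det}. If $\ell$ is odd and $u$ is even, it is trivial because $\alpha t_\alpha$ is a square. If $u$ is odd, then $\nu$ and $n$ are odd, and $\delta$ is a character of $G_{\Q,S}$ of order at most $2$. Then $V\otimes\delta$ is of the given type and has trivial determinant, and its image still contains the perfect group $G_n$. In every case $G_n$ is a quotient of $G_{\Q,S}$.

Taking the union of the sets $S$ over the three cases and the finitely many pairs $(u_0,j)$ completes the proof of Theorem \ref{main}. \qed

\medskip
\noindent{\bf Remark:} The number of $G_n$-extensions of $\Q$ unramified outside $S$ tends to infinity with $n$. Indeed, the number of possible choices of $N_1$ in Lemma \ref{blocks} tends to infinity with $m$. The orders of the eigenvalues of inertia at $w_0$ determine $N_1$, and automorphisms of $G_n$ preserve these orders. So different choices of $N_1$ give different fields.

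\end{document}
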